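\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[authoryear,round]{natbib}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\I}{\mathbb{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Sharp Limits of Inference on the Mean Outcome\\ under Optimal Treatment Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

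\begin{abstract}
Inference on the mean outcome under an optimal treatment regime (OTR) is nonregular when the treatments tie on a subgroup of positive probability. For this case, Xu and Guo (2025) derived a variance lower bound within a class of doubly robust asymptotically linear estimators. We prove that the bound holds for all estimators, in the local asymptotic minimax sense, and we attain it under weaker conditions with an estimator that needs no smoothing parameter. We then determine when such inference is possible. Suppose the propensity score is known, the treatment contrast is an $s$-smooth function of $d$ covariates, and the margin exponent is $\alpha$. Uniformly asymptotically normal root-$n$ inference is possible if and only if $2\alpha s>d$, and one adaptive estimator is then efficient. For all $s$, $\alpha$ and $d$, the minimax rate is $n^{-1/2}+\{(\log n/n)^{s/(2s+d)}/\log n\}^{1+\alpha}$. The case $\alpha=0$ also closes the logarithmic gap left by Lepski, Nemirovski and Spokoiny (1999) for estimating the $L_1$ norm over H\"older balls.
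\end{abstract}

\section{Introduction}
An optimal treatment regime (OTR) gives each patient the treatment with the larger conditional mean outcome. The mean outcome under the OTR is the most that personalization on the recorded covariates can achieve. A confidence interval (CI) for it therefore helps to decide whether a personalized strategy is worth developing.

When the OTR is unique, this parameter has a classical efficiency theory \citep{luedtke}. When the treatments tie on a subgroup of positive probability, it is not pathwise differentiable in the nonparametric model, and regular estimators do not exist there \citep{hirano,luedtke}. We call this case nonregularity.

Several methods give root-$n$ CIs under nonregularity, including online estimation \citep{luedtke}, subbagging \citep{shi} and softmax smoothing \citep{whitehouse}. Related methods for Markov decision processes are studied by \citet{wei} and \citet{lu}. \citet{chen} analyze plug-in estimation when the contrast has a regular zero set. \citet{ponomarev} show that a suboptimal regime can improve one-sided inference to first order unless a margin condition holds uniformly.

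The closest work is \citet{xu}. They found the tie-breaking weight with the smallest variance and built it into an adaptive smoothing estimator. Their main theorem shows that this estimator is optimal among robust asymptotically linear unbiased estimators. Three questions remain. First, an estimator outside that class might do better. Second, their guarantee is for a fixed distribution and needs a moment-comparability condition, together with further conditions to select the smoothing parameter. Third, all the methods above that allow ties need the contrast to be estimated quickly. To our knowledge, it has been open whether this is a limit of the methods or of the problem.

We answer all three questions for a binary treatment at a single time point. Methodologically, we propose an estimator that abstains on apparent ties and chooses its threshold by a universal penalty. It attains the variance of \citet{xu} under weaker conditions, and uniformly in the distribution (Theorem~\ref{thm:valid}). Theoretically, we show that no estimator or CI improves on this variance locally (Theorem~\ref{thm:lam}). In H\"older models with known propensity score, we find the minimax rate including its logarithmic factor (Theorem~\ref{thm:rate}) and the exact threshold for efficient inference (Theorem~\ref{thm:threshold}).

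The rate result builds on the theory of nonsmooth functionals \citep{lns,cai,han}. For the $L_1$ norm of an $s$-smooth function in white noise, \citet{lns} proved the upper bound $(n\log n)^{-s/(2s+1)}$ and a lower bound smaller by a power of $\log n$. \citet{han} showed that this upper bound is sharp over Besov balls with finite integrability index. They left the H\"older case open and suggested that the same rate is sharp there. Our multiscale estimator shows that the H\"older rate is strictly faster (Corollary~\ref{cor:l1}).

Section 2 gives the setting, the proposed method and its validity. Section 3 establishes efficiency among all estimators. Section 4 gives the minimax rate and the threshold. Section 5 is a discussion, and all proofs are in the supplementary material.

\section{Methodology}
In this section, we fix notation, describe the estimator and state its asymptotic distribution.

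\subsection{Problem Setting}
We observe $n$ independent copies of $O=(X,A,Y)\sim P$, with covariates $X$, treatment $A\in\{0,1\}$ and outcome $Y$. Let $\pi_a(x)=P(A=a\mid X=x)$. Let $\mu_a(x)$ and $\sigma_a^2(x)$ be the mean and variance of $Y$ given $X=x$ and $A=a$, and let $\tau=\mu_1-\mu_0$ be the contrast. Under consistency and no unmeasured confounding, the mean outcome under OTR is
\[
V(P)=E\max\{\mu_0(X),\mu_1(X)\}.
\]
Fix $c_0\in(0,1/2)$. We write $\cM(\alpha,L)$ for the distributions that satisfy Assumption~\ref{as:model}. In Sections 2 and 3 we take $\alpha>0$.

\begin{assumption}[Overlap and Margin]\label{as:model}
$EY^2<\infty$, $c_0\le\pi_1\le1-c_0$, and $P(0<|\tau(X)|\le t)\le Lt^\alpha$ for all $t>0$.
\end{assumption}

The probability of a tie, $P(\tau(X)=0)$, is unrestricted. For a decision function $D$ define
\[
\Gamma_a=\mu_a(X)+\frac{\I\{A=a\}}{\pi_a(X)}\{Y-\mu_a(X)\},\qquad \psi(D)=D(X)\Gamma_1+\{1-D(X)\}\Gamma_0 .
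\]
The weight of \citet{xu} and the associated decision function are
\begin{equation}\label{eq:w}
w=\frac{\pi_1\sigma_0^2}{\pi_1\sigma_0^2+\pi_0\sigma_1^2},\qquad D^*=\I\{\tau>0\}+w\,\I\{\tau=0\},
\end{equation}
where $w=\pi_1$ if the denominator vanishes. Under homoscedasticity, $w=\pi_1$ everywhere. Put $\phi=\psi(D^*)-V(P)$. Its variance is, with $0/0=0$,
\begin{equation}\label{eq:bound}
\sigma_*^2(P)=\Var(\max\{\mu_0,\mu_1\})+E\left[\I\{\tau>0\}\frac{\sigma_1^2}{\pi_1}+\I\{\tau<0\}\frac{\sigma_0^2}{\pi_0}+\I\{\tau=0\}\frac{\sigma_0^2\sigma_1^2}{\pi_1\sigma_0^2+\pi_0\sigma_1^2}\right].
\end{equation}

We write $\|\cdot\|_q$ for the $L^q(P)$ norm, $\sgn(0)=0$, $\Phi$ for the standard normal distribution function and $z_\eta$ for its upper $\eta$-quantile. Norms and expectations of fitted functions are over a fresh observation, with the fit held fixed. The constants $c,C>0$ may change from line to line.

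\subsection{Proposed Method: Adaptive Abstention}
Given a fitted contrast $\wh\tau$, consider the rules $\delta_h=\sgn(\wh\tau)\I\{|\wh\tau|>h\}$ for $h\ge0$. The value $0$ means that the rule abstains, and we then use the weight \eqref{eq:w}. Abstaining on ties reduces variance, while abstaining elsewhere creates bias. We balance the two by charging a small price $\lambda_n$ for each decision and maximizing the estimated net gain on a separate fold. Pricing abstention is a classical device in classification \citep{chow,herbei}, and \citet{sawarni} use it for policy learning.

\begin{algorithm}[ht]
\caption{The Adaptive Abstention Estimator and Its Confidence Interval}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input}: Folds $\cI_1,\cI_2,\cI_3$, indexed modulo 3, whose sizes differ by at most one; $\lambda_n=n^{-1/2}\log n$. Carry out steps 2 to 4 for $j=1,2,3$.
\State \textbf{Training}: On $\cI_j$, fit $\wh\pi_1$, $\wh\mu_0$, $\wh\mu_1$, $\wh\tau$ and $\wh w$. Set $\wh\pi_0=1-\wh\pi_1$ and define $\wh\Gamma_a$ by plugging in.
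\State \textbf{Selection}: Let $\wh\delta=\delta_{\wh h}$, where $\wh h$ is the smallest maximizer over $h\ge0$ of
\[
\sum_{i\in\cI_{j+1}}\bigl\{(\wh\Gamma_{1i}-\wh\Gamma_{0i})\,\delta_h(X_i)-\lambda_n|\delta_h(X_i)|\bigr\}.
\]
\State \textbf{Evaluation}: Put $\wh D=\I\{\wh\delta=1\}+\wh w\,\I\{\wh\delta=0\}$, and for $i\in\cI_{j+2}$ let $\wh\psi_i=\wh D(X_i)\wh\Gamma_{1i}+\{1-\wh D(X_i)\}\wh\Gamma_{0i}$.
\State \textbf{Output}: $\wh V=n^{-1}\sum_i\wh\psi_i$, $\wh\sigma^2=n^{-1}\sum_i(\wh\psi_i-\wh V)^2$, and the CI $\wh V\pm z_{\eta/2}\wh\sigma/\sqrt n$.
\end{algorithmic}
\end{algorithm}

The selection step only requires sorting $|\wh\tau(X_i)|$. It uses neither $\alpha$ nor the accuracy of $\wh\tau$.

\subsection{Validity}
We let the distribution $P=P_n$ vary with $n$, so that our conclusions are uniform. A fixed distribution is a special case.

\begin{assumption}[Nuisance Estimation]\label{as:nuis}
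With probability tending to one, $\wh\pi_1$ is bounded away from $0$ and $1$ by a fixed constant, and $0\le\wh w\le1$. For $a=0,1$,
\[
\|\wh\pi_1-\pi_1\|_2+\|\wh\mu_a-\mu_a\|_2+\|(\wh w-w)\I\{\tau=0\}\|_2=o_p(1),\qquad \|\wh\pi_1-\pi_1\|_2\|\wh\mu_a-\mu_a\|_2=o_p(n^{-1/2}).
\]
\end{assumption}

\begin{assumption}[Contrast Estimation]\label{as:tau}
Let $b_n=n^{-1/(2+2\alpha)}$. For every fixed $\epsilon>0$,
\[
E\bigl[|\wh\tau-\tau|\,\I\{|\wh\tau-\tau|>\epsilon b_n\}\bigr]=o_p(n^{-1/2}).
\]
\end{assumption}

\begin{theorem}[Validity of $\wh V$]\label{thm:valid}
Let $P_n\in\cM(\alpha,L)$, with $Y^2$ uniformly integrable under $(P_n)$ and $\liminf\sigma_*(P_n)>0$. Under Assumptions~\ref{as:nuis} and~\ref{as:tau},
\[
\wh V-V(P_n)=\frac1n\sum_{i=1}^n\phi(O_i)+o_p(n^{-1/2}),\qquad \frac{\wh\sigma}{\sigma_*(P_n)}\to_p1,\qquad \frac{\sqrt n\{\wh V-V(P_n)\}}{\wh\sigma}\to_dN(0,1).
\]
\end{theorem}

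Assumption~\ref{as:nuis} is the usual doubly robust condition \citep{chernozhukov}, together with consistency of $\wh w$. Under homoscedasticity one takes $\wh w=\wh\pi_1$. Since $b_n^{1+\alpha}=n^{-1/2}$, Markov's inequality shows that Assumption~\ref{as:tau} holds whenever, for some $q\in[1,\infty]$,
\begin{equation}\label{eq:q}
\|\wh\tau-\tau\|_q=o_p\bigl(b_n^{1+\alpha/q}\bigr).
\end{equation}
The rate conditions of \citet{shi} and \citet{whitehouse} correspond to $q=2$. Assumptions 6 and 7 and the moment-comparability condition of \citet{xu} imply \eqref{eq:q} with $q=3$, and they remark that larger $q$ can also be used. Theorem~\ref{thm:valid} covers all these rates with one procedure. It needs neither moment comparability nor their conditions for tuning (their Assumption 9 and (C1)--(C3)). In particular, $\wh\tau$ need not be undersmoothed. Section~\ref{sec:threshold} shows that the exponent in $b_n$ cannot be improved.

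\section{Efficiency Optimality}
In this section, we show that \eqref{eq:bound} is a lower bound for every estimator and that $\wh V$ attains it.

\subsection{Pathwise Differentiability under Nonregularity}
Pathwise differentiability fails in the nonparametric model along paths that turn ties into small nonzero effects. Such paths put a fixed mass arbitrarily close to zero, so they leave $\cM(\alpha,L)$. Relative to the margin model, which the methods above already assume, the parameter is differentiable.

\begin{proposition}[Differentiability]\label{prop:diff}
Fix $P\in\cM(\alpha,L)$ and let $\phi$ be computed under $P$. As $\varrho=\|dQ/dP-1\|_\infty\to0$ with $Q\in\cM(\alpha,L)$ and $Q\ll P$,
\[
V(Q)-V(P)=E_Q\phi+o(\varrho).
\]
\end{proposition}

\subsection{Optimality among All Estimators}
Define the local neighborhoods
\[
\cU_n(r)=\{Q\in\cM(\alpha,L):Q\ll P,\ \|dQ/dP-1\|_\infty\le r/\sqrt n\}.
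\]
A loss is a nonnegative function $\ell(x)$ that is nondecreasing in $|x|$ and symmetric. Let $\mathsf N$ be standard normal.

\begin{theorem}[Efficiency Optimality of $\wh V$]\label{thm:lam}
Let $P\in\cM(\alpha,L')$ with $L'<L$, and suppose $\sigma_*=\sigma_*(P)>0$.
\begin{enumerate}
\item[(a)] For every sequence of estimators $T_n$ and every loss $\ell$,
\[
\sup_{r>0}\ \liminf_{n\to\infty}\ \sup_{Q\in\cU_n(r)}E_Q\,\ell\bigl(\sqrt n\{T_n-V(Q)\}\bigr)\ge E\ell(\sigma_*\mathsf N).
\]
\item[(b)] Suppose a CI has asymptotic coverage at least $1-\eta$ uniformly over $\cU_n(r)$, for every $r$. If its length is at most $2a/\sqrt n$ with $P$-probability tending to one, then $a\ge z_{\eta/2}\sigma_*$.
\item[(c)] Suppose Assumptions~\ref{as:nuis} and~\ref{as:tau} hold under $P$. Then under every sequence $Q_n\in\cU_n(r)$ we have $\sqrt n\{\wh V-V(Q_n)\}\to_dN(0,\sigma_*^2)$ and $\wh\sigma\to_p\sigma_*$. Hence Algorithm~\ref{alg} attains (a) for bounded continuous losses, and its CI has the coverage and the minimal asymptotic length in (b).
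\end{enumerate}
\end{theorem}

The condition $L'<L$ only says that $P$ is not on the boundary of the model. Theorem~\ref{thm:lam} does not require the competitors to be asymptotically linear, unbiased or doubly robust, and it allows heteroscedasticity.

The proof also recovers the bound of \citet{xu}. Our least favorable paths $P_t$ change neither $\pi_1$ nor $\sgn\tau$. A square-integrable influence function $f$ in their class therefore satisfies $E_{P_t}f=V(P_t)$. Differentiating at $t=0$ and applying the Cauchy--Schwarz inequality gives $\Var(f)\ge\sigma_*^2$.

\section{Minimax Optimality}
In this section, we determine how much smoothness efficient inference needs and what can be achieved with less.

\subsection{The H\"older Model}
Let $\|f\|_{C^s}$ be the maximum of the sup norms of the derivatives of $f$ of order at most $\lceil s\rceil-1$ and the $(s-\lceil s\rceil+1)$-H\"older seminorms of those of order $\lceil s\rceil-1$.

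\begin{definition}[H\"older Model]
Fix $s>0$, $\alpha\ge0$ and a known propensity score $\pi_1$ with values in $[c_0,1-c_0]$. The model $\cH=\cH(s,\alpha,L)$ consists of the $P\in\cM(\alpha,L)$ with this propensity score such that
\begin{enumerate}
\item[(i)] $X\in[0,1]^d$, $|Y|\le1$, $\min(\sigma_0^2,\sigma_1^2)\ge1/L$ and $\|\tau\|_{C^s}\le L$;
\item[(ii)] $X$ has a density bounded by $L$, and $P(\|X-x\|_\infty\le r)\ge r^d/L$ for all $x$ in its support and $0<r\le1$.
\end{enumerate}
Fix any $\gamma\in(0,\min(s,1)]$. The submodel $\cH_0$ also requires $\mu_0$, $\sigma_0^2$ and $\sigma_1^2$ to be $\gamma$-H\"older with constant $L$.
\end{definition}

Condition (ii) is a version of the strong density assumption of \citet{audibert}. We assume throughout that $L$ exceeds a constant depending only on $d$.

\subsection{Minimax Rate}
\begin{theorem}[Minimax Rate]\label{thm:rate}
For all $s>0$, $\alpha\ge0$ and $d\ge1$,
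\[
\inf_{T_n}\sup_{P\in\cH}E_P|T_n-V(P)|\asymp n^{-1/2}+\rho_n^{1+\alpha},\qquad \rho_n=\frac1{\log n}\Bigl(\frac{\log n}{n}\Bigr)^{s/(2s+d)}.
\]
The same rate holds over $\cH_0$.
\end{theorem}

The term $n^{-1/2}$ dominates exactly when $2\alpha s\ge d$. Otherwise the optimal estimator evaluates a signed decision function whose expectation is a polynomial approximation of $\I\{\tau>0\}$ of degree about $\log n$. Polynomial approximation after screening is familiar from \citet{cai} and \citet{han}. There the polynomial is applied to a smoothed version of the function, and the smoothing bias limits the rate.

We remove that bias by combining about $\log n$ bandwidths. We place the differences between successive bandwidths in a power series, compose the series with the polynomial, and truncate. H\"older smoothness makes the truncation error exponentially small, while the variance grows only by a small power of $n$. The telescoping over levels is in the spirit of multilevel Monte Carlo \citep{giles}. The lower bound uses moment matching \citep{lns,cai} with sparse priors, as in \citet{collier}.

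The same proof settles the H\"older case of the $L_1$ norm problem.

\begin{corollary}[The $L_1$ Norm]\label{cor:l1}
In the white noise model $dY(t)=f(t)\,dt+n^{-1/2}dW(t)$ on $[0,1]$, for all $s,L>0$,
\[
\inf_{T_n}\sup_{\|f\|_{C^s}\le L}E\Bigl|T_n-\int_0^1|f|\Bigr|\asymp n^{-s/(2s+1)}(\log n)^{-(s+1)/(2s+1)} .
\]
\end{corollary}

\subsection{The Threshold for Efficient Inference}\label{sec:threshold}
\begin{theorem}[Sharp Threshold]\label{thm:threshold}
\leavevmode
\begin{enumerate}
\item[(a)] Let $2\alpha s>d$. There are fitted functions, which use an upper bound on $s$ but not $s$, $\alpha$, $L$ or $\gamma$, for which Theorem~\ref{thm:valid} applies at every fixed $P\in\cH$ and along every sequence in $\cH_0$. Moreover, Theorem~\ref{thm:lam} holds with $\cH(s,\alpha,\cdot)$ in place of $\cM(\alpha,\cdot)$.
\item[(b)] Let $2\alpha s\le d$. There are no estimators $T_n$ and uniformly bounded constants $\varsigma_n(P)>0$ such that $\sqrt n\{T_n-V(P)\}/\varsigma_n(P)\to_dN(0,1)$ uniformly over $\cH_0$.
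\item[(c)] Let $2\alpha s<d$. For every sequence $T_n$ there is a fixed $P\in\cH_0$ under which $\sqrt n\{T_n-V(P)\}$ is not bounded in probability.
\end{enumerate}
\end{theorem}

Three consequences follow. First, at the usual rate $n^{-s/(2s+d)}$, condition \eqref{eq:q} reads $2\alpha s>d(q+\alpha)/(q-1)$. The ranges for $q=2$ and $q=3$ are therefore strictly smaller than the true range $2\alpha s>d$, which they approach only as $q\to\infty$. Second, on the boundary $2\alpha s=d$, the root-$n$ rate is attainable but uniform asymptotic normality is not.

Third, the exponent in Assumption~\ref{as:tau} is optimal, even for a fixed distribution. Given $\beta<1/(2+2\alpha)$, choose $s$ with $\beta<s/(2s+d)<1/(2+2\alpha)$. The estimator in Section~\ref{sec:proofa} then satisfies Assumption~\ref{as:tau} with $n^{-\beta}$ in place of $b_n$. Yet by (c), no estimator is root-$n$ consistent throughout the model.

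When $\alpha s\le1$, the lower bounds in Theorems~\ref{thm:rate} and~\ref{thm:threshold}(b) hold even if $X$ is known to be uniform on $[0,1]^d$. When $\alpha s>1$, our constructions use a disconnected support, as do those of \citet{audibert}.

\section{Discussion}
Under a margin condition with fixed constants, ties do not obstruct classical efficiency theory. The variance found by \citet{xu} is the local asymptotic minimax bound among all estimators. The obstruction comes from effects that are nonzero but too small to detect, and in the H\"older model it appears exactly when $2\alpha s\le d$.

Several questions remain. Theorems~\ref{thm:valid} and~\ref{thm:lam} allow an unknown propensity score, but the upper bounds in Section 4 assume that it is known. A rough unknown propensity score may move the threshold. The multiscale estimator uses the model parameters and is intended as a theoretical construction. Finally, we have not studied finite-sample performance or dynamic regimes.

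\clearpage
\begin{center}{\Large\bfseries SUPPLEMENTARY MATERIAL}\end{center}
Appendix A proves the results of Sections 2 and 3. Appendix B proves the upper bounds of Section 4. Appendix C proves the lower bounds and Corollary~\ref{cor:l1}.

\appendix
\section{Proofs of Validity and Efficiency Optimality}
\subsection{Proof of Theorem~\ref{thm:valid}}
Fix $j$ in Algorithm~\ref{alg} and condition on the training fold. Write $\lambda=\lambda_n$, $e=\wh\tau-\tau$ and $\delta^*=\sgn\tau$.

\emph{Step 1: Nuisance errors.} We have
\begin{align}
\wh\Gamma_a-\Gamma_a&=(\wh\mu_a-\mu_a)\Bigl(1-\frac{\I\{A=a\}}{\wh\pi_a}\Bigr)+\I\{A=a\}(Y-\mu_a)\Bigl(\frac1{\wh\pi_a}-\frac1{\pi_a}\Bigr),\notag\\
B_a:=E(\wh\Gamma_a\mid X)-\mu_a&=(\wh\mu_a-\mu_a)(1-\pi_a/\wh\pi_a).\label{eq:dr}
\end{align}
By overlap and Jensen's inequality, $\mu_a^2$ and $\Gamma_a^2$ are uniformly integrable. Assumption~\ref{as:nuis} therefore gives $\|\wh\Gamma_a-\Gamma_a\|_2=o_p(1)$ and $\|B_a\|_1=o_p(n^{-1/2})$.

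\emph{Step 2: The population criterion.} For $\delta$ with values in $\{-1,0,1\}$, define
\[
J(\delta)=E(\tau\delta-\lambda|\delta|),\qquad R(\delta)=E(|\tau||\delta-\delta^*|),\qquad S(\delta)=P(\delta\ne\delta^*).
\]
Then
\begin{equation}\label{eq:J}
J(\delta^*)-J(\delta)=R(\delta)+\lambda P(\tau=0,\delta\ne0)-\lambda P(\tau\ne0,\delta=0).
\end{equation}
Splitting at $|\tau|=4\lambda$ gives $P(\tau\ne0,\delta\ne\delta^*)\le L(4\lambda)^\alpha+R(\delta)/(4\lambda)$. Hence
\begin{equation}\label{eq:curv}
J(\delta^*)-J(\delta)\ge R(\delta)+\lambda S(\delta)-2\lambda P(\tau\ne0,\delta\ne\delta^*)\ge\tfrac12R(\delta)+\lambda S(\delta)-C\lambda^{1+\alpha},
\end{equation}
and $\lambda^{1+\alpha}=o(n^{-1/2})$.

\emph{Step 3: A good threshold exists.} By Assumption~\ref{as:tau}, there is a deterministic $h_n=o(b_n)$ with $h_n\ge b_n/\log n$ and $E(|e|\I\{|e|>h_n\})=o_p(n^{-1/2})$. Markov's inequality then gives $P(|e|>h_n)=o_p(1/\log n)$. Let $\delta^\circ=\delta_{h_n}$. If $\tau\ne0$ and $\delta^\circ\ne\delta^*$, then $|\tau|\le h_n+|e|$. So
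\[
R(\delta^\circ)\le2L(2h_n)^{1+\alpha}+4E(|e|\I\{|e|>h_n\})=o_p(n^{-1/2}).
\]
Also $P(\tau=0,\delta^\circ\ne0)\le P(|e|>h_n)$. By \eqref{eq:J}, $J(\delta^*)-J(\delta^\circ)\le o_p(n^{-1/2})$. By \eqref{eq:curv}, $S(\delta^\circ)=o_p(1)$.

\emph{Step 4: The selected threshold is good.} Let $\mathbb G$ be the empirical process of the selection fold. For any fixed square-integrable $\xi$,
\begin{equation}\label{eq:max}
E\sup_h\bigl|\mathbb G(\xi\I\{|\wh\tau|>h\})\bigr|\le4\|\xi\|_2 .
\end{equation}
To see this, symmetrize, order the observations by $|\wh\tau|$, and apply Doob's $L^2$ inequality to the Rademacher partial sums.

Take $\xi=(\wh\Gamma_1-\wh\Gamma_0)\sgn\wh\tau-\lambda$ and $f_h=\xi(\I\{|\wh\tau|>h\}-\I\{|\wh\tau|>h_n\})$. The empirical criterion at $\wh h$ is at least that at $h_n$. With \eqref{eq:curv} and Steps 1 and 3, this gives
\begin{equation}\label{eq:basic}
\tfrac12R(\wh\delta)+\lambda S(\wh\delta)\le Cn^{-1/2}|\mathbb Gf_{\wh h}|+o_p(n^{-1/2}).
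\end{equation}
By \eqref{eq:max} the right side is $O_p(n^{-1/2})$, so $S(\wh\delta)=O_p(1/\log n)$.

Hence there is a deterministic $\epsilon_n\to0$ such that $\wh h\in H=\{h:P(\delta_h\ne\delta^\circ)\le\epsilon_n\}$ with probability tending to one. The set $H$ depends only on the training fold. The events $\{\delta_h\ne\delta^\circ\}$ are nested on each side of $h_n$, so their union $U$ over $h\in H$ has probability at most $2\epsilon_n$. For $h\in H$ we have $f_h=f_h\I_U$, and $\|\xi\I_U\|_2=o_p(1)$ by Step 1. Applying \eqref{eq:max} to $\xi\I_U$ gives $\mathbb Gf_{\wh h}=o_p(1)$. Now \eqref{eq:basic} gives $R(\wh\delta)=o_p(n^{-1/2})$.

\emph{Step 5: Evaluation.} Condition also on the selection fold. We have
\[
\|\wh D-D^*\|_2^2\le S(\wh\delta)+\|(\wh w-w)\I\{\tau=0\}\|_2^2=o_p(1).
\]
By uniform integrability, $\|\wh\psi-\psi(D^*)\|_2=o_p(1)$. Since $|\wh D-D^*|\le|\wh\delta-\delta^*|$ on $\{\tau\ne0\}$,
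\[
|E\wh\psi-V(P_n)|\le R(\wh\delta)+\|B_0\|_1+\|B_1\|_1=o_p(n^{-1/2}).
\]
Chebyshev's inequality on each evaluation fold now gives the linear expansion. Markov's inequality gives $n^{-1}\sum_i\{\wh\psi_i-\psi_i(D^*)\}^2=o_p(1)$. As $\phi^2$ is uniformly integrable, the weak law for triangular arrays and Lindeberg's theorem give the other two claims. \qed

\subsection{Proof of Proposition~\ref{prop:diff}}
Write $dQ/dP=1+g$ and $\varepsilon=Y-\mu_A(X)$, and let $\varrho\le1/2$. Then $|\pi_{a,Q}-\pi_a|\le C\varrho$ and
\[
|\mu_{a,Q}-\mu_a|=\frac{|E(g\varepsilon\mid X,A=a)|}{E(1+g\mid X,A=a)}\le2\varrho\,\sigma_a(X).
\]
Identity \eqref{eq:dr}, applied under $Q$ with the nuisance functions of $P$, gives
\[
E_Q\psi(D^*)=E_Q\{D^*\mu_{1,Q}+(1-D^*)\mu_{0,Q}\}+O(\varrho^2).
\]
Let $\Delta=|\tau_Q-\tau|$, so that $E_Q\Delta^2\le C\varrho^2$. The expectation on the right differs from $V(Q)$ by at most
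\[
E_Q\bigl[|\tau_Q|\I\{\sgn\tau_Q\ne\sgn\tau\}\bigr]\le E_Q\bigl[\Delta\I\{0<|\tau_Q|\le\Delta\}\bigr]\le C\varrho\,\bigl\{Q(0<|\tau_Q|\le\varrho^{1/2})+Q(\Delta>\varrho^{1/2})\bigr\}^{1/2}.
\]
The two probabilities are at most $L\varrho^{\alpha/2}$ and $C\varrho$, so the bound is $o(\varrho)$. \qed

\subsection{Proof of Theorem~\ref{thm:lam}}\label{sec:prooflam}
(a) We use the local asymptotic minimax theorem \citep[Theorem 8.11]{vdv}. Let $(P_t)$ be differentiable in quadratic mean at $0$ with score $g\ne0$, and let $V(P_t)$ have derivative $\dot V$ at $0$. Then every sequence $T_n$ satisfies
\[
\sup_{F\text{ finite}}\liminf_n\max_{t\in F}E_{P_{t/\sqrt n}}\ell\bigl(\sqrt n\{T_n-V(P_{t/\sqrt n})\}\bigr)\ge E\ell(\mathsf N\dot V/\|g\|_2).
\]
Consider paths
\begin{equation}\label{eq:path}
dP_t=\{1+tu(X)\}\{1+tv(O)\}\,dP,\qquad u,v\text{ bounded},\quad Eu=0,\quad E(v\mid X,A)=0 .
\end{equation}
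They leave $\pi_1$ unchanged and have score $g=u+v$. If $P_t$ stays in the model for small $t$, then $\dot V=E\phi g$ by Proposition~\ref{prop:diff}. It suffices to find such paths with scores $g_k\to\phi$ in $L^2(P)$. Indeed, then $\dot V/\|g_k\|_2\to\sigma_*$, and Fatou's lemma for normal densities gives (a).

Note that
\[
\phi=\max(\mu_0,\mu_1)-V(P)+\varepsilon\Bigl\{\frac{AD^*}{\pi_1}+\frac{(1-A)(1-D^*)}{\pi_0}\Bigr\}.
\]
Let $u_k$ be $\max(\mu_0,\mu_1)$ clipped to $[-k,k]$ and centered. Let $\varepsilon_k$ be $\varepsilon$ clipped to $[-k,k]$, and put $s_{k,a}=E(\varepsilon_k\varepsilon\mid X,A=a)$, which increases to $\sigma_a^2$. Define $w_k$ and $D_k$ by \eqref{eq:w} with $s_{k,a}$ in place of $\sigma_a^2$. Let $G_k=\{\sigma_0^2+\sigma_1^2\le k\}\setminus\{0<|\tau|<1/k\}$ and
\[
v_k=\I_{G_k}\{\varepsilon_k-E(\varepsilon_k\mid X,A)\}\Bigl\{\frac{AD_k}{\pi_1}+\frac{(1-A)(1-D_k)}{\pi_0}\Bigr\}.
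\]
By dominated convergence, $u_k+v_k\to\phi$ in $L^2(P)$. Under the corresponding path,
\[
\tau_t=\tau+t\,\I_{G_k}\Bigl\{\frac{D_ks_{k,1}}{\pi_1}-\frac{(1-D_k)s_{k,0}}{\pi_0}\Bigr\}.
\]
The term in braces is bounded on $G_k$, and it vanishes on $\{\tau=0\}$ by the definition of $w_k$. Thus $\tau_t=\tau(1+tb)$ for a bounded function $b$. For small $t$ and all $x>0$,
\[
P_t(0<|\tau_t|\le x)\le(1+C|t|)(1-C|t|)^{-\alpha}L'x^\alpha\le Lx^\alpha .
\]
So the path stays in $\cM(\alpha,L)$.

(b) For $Q_n\in\cU_n(r)$ we have $E_P(dQ_n^n/dP^n)^2\le e^{r^2}$, so $Q_n^n$ is contiguous to $P^n$. The midpoint $T_n$ of the CI therefore satisfies $\limsup_n\sup_{Q\in\cU_n(r)}Q(\sqrt n|T_n-V(Q)|>a)\le\eta$. Part (a) with $\ell(x)=\I\{|x|>a\}$ gives $2\Phi(-a/\sigma_*)\le\eta$.

(c) By contiguity, the expansion of Theorem~\ref{thm:valid} at $P$ and the limit $\wh\sigma\to_p\sigma_*$ also hold under $Q_n$. By Proposition~\ref{prop:diff},
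\[
\sqrt n\{\wh V-V(Q_n)\}=n^{-1/2}\sum_i\{\phi(O_i)-E_{Q_n}\phi\}+o_p(1).
\]
Since $dQ_n/dP\to1$ uniformly, Lindeberg's theorem applies, with limiting variance $\sigma_*^2$. \qed

\section{Proofs of the Upper Bounds}
Throughout, $P\in\cH$ and constants are uniform over $\cH$. Put $Z=AY/\pi_1(X)-(1-A)Y/\pi_0(X)$, so that $|Z|\le1/c_0$ and $E(Z\mid X)=\tau$. Fix $p>1+\alpha$. Summing the margin condition over the shells $2^k\epsilon<|\tau|\le2^{k+1}\epsilon$ gives
\begin{equation}\label{eq:peel}
E\bigl[|\tau|(1+|\tau|/\epsilon)^{-p}\bigr]\le C\epsilon^{1+\alpha}\qquad(\epsilon>0).
\end{equation}

\subsection{Two Lemmas and Their Proofs}
Fix a degree $k_0\ge\lceil s\rceil-1$. Given $N$ observations and $h\le1$, fit a polynomial of degree $k_0$ to $Z$ by least squares on the window $\|X_i-x\|_\infty\le h$. Let $\wh\tau_h(x)$ be its value at $x$, or $0$ if the fit is not unique. Write $\bX$ for the collection of covariates. The first lemma is standard; compare \citet{audibert}.

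\begin{lemma}\label{lem:lp}
For each $x$ in the support of $X$ there is an event determined by $\bX$, of probability at least $1-C\exp(-cNh^d)$, on which
\[
|E\{\wh\tau_h(x)\mid\bX\}-\tau(x)|\le Ch^s,\qquad P\bigl(|\wh\tau_h(x)-E\{\wh\tau_h(x)\mid\bX\}|>t\mid\bX\bigr)\le2e^{-cNh^dt^2}\quad(t>0).
\]
\end{lemma}
\begin{proof}
Let $U(u)$ list the monomials of degree at most $k_0$. Put $U_i=U((X_i-x)/h)\I\{\|X_i-x\|_\infty\le h\}$ and $\wh S=(Nh^d)^{-1}\sum_iU_iU_i^\top$. If $f$ is the density of $X$, then $E\wh S=\int_{[-1,1]^d}UU^\top f(x+hu)\,du$. The weight $f(x+hu)$ is at most $L$ and has integral at least $1/L$.

By compactness there is $\kappa>0$ such that $\{u\in[-1,1]^d:|\beta^\top U(u)|\le\kappa\}$ has measure at most $1/(2L^2)$ for every unit vector $\beta$. So the eigenvalues of $E\wh S$ are at least $\kappa^2/(2L)$. Take the event $\|\wh S-E\wh S\|\le\kappa^2/(4L)$. Bernstein's inequality for each entry gives the stated probability.

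On this event $\wh\tau_h(x)=\sum_iW_iZ_i$, where $|W_i|\le C/(Nh^d)$, at most $CNh^d$ weights are nonzero, and the weights reproduce polynomials of degree $k_0$. Taylor's theorem and Hoeffding's inequality finish the proof.
\end{proof}

\begin{lemma}\label{lem:poly}
For all large $K$ there is a polynomial $q(t)=\sum_{k=0}^Ka_kt^k$ with $\sum_k|a_k|\le C^K$ and $|q(t)-\I\{t>0\}|\le C(1+K|t|)^{-p}$ on $[-1,1]$.
\end{lemma}
\begin{proof}
Fix an integer $b$ with $2b-1\ge p$, and let $k$ be the largest odd integer with $2bk\le K$. Let $\mathsf C_k$ be the Chebyshev polynomial, so that $|\mathsf C_k(u)|=|\sin(k\arcsin u)|$. Put $F(u)=\{\mathsf C_k(u)/u\}^{2b}$ and $q(t)=\int_{-1}^tF\big/\int_{-1}^1F$.

We have $F(u)\ge(2k/\pi)^{2b}$ for $|u|\le1/k$, and $F(u)\le u^{-2b}$ on $[-1,1]$. Hence $\int_{-1}^1F\ge ck^{2b-1}$ and $|q(t)-\I\{t>0\}|\le\min\{1,C(k|t|)^{1-2b}\}$. By the three-term recurrence, the absolute coefficients of $\mathsf C_k$ sum to at most $3^k$. This gives the coefficient bound.
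\end{proof}

\subsection{Proof of the Upper Bound in Theorem~\ref{thm:rate}}\label{sec:upper}
Split the sample into thirds. We build a real-valued function $\wh D$ from the first two. Let $\wt V$ be the average of $(1-A)Y/\pi_0(X)+\wh D(X)Z$ over the last third. Conditioning on $\wh D$ gives
\begin{equation}\label{eq:risk}
E|\wt V-V(P)|\le Cn^{-1/2}\Bigl(1+E\int\wh D^2dP_X\Bigr)^{1/2}+E|W|,\qquad W=\int\tau\,(\wh D-\I\{\tau>0\})\,dP_X .
\end{equation}
Here and in the rest of this subsection, $E$ also averages over the data.

First let $2\alpha s\ge d$. Take $h=n^{-1/(2s+d)}$ and $\wh D=\I\{\wh\tau_h>0\}$. By Lemma~\ref{lem:lp} and $|\tau|\le2$, the probability that $\wh D(x)\ne\I\{\tau(x)>0\}$ is at most $C\exp\{-c\tau(x)^2h^{-2s}\}$. By \eqref{eq:peel}, $E|W|\le Ch^{s(1+\alpha)}\le Cn^{-1/2}$.

Now let $2\alpha s<d$. Set
\[
h=(\log n/n)^{1/(2s+d)},\qquad M=Bh^s,\qquad K=\lfloor\zeta\log n\rfloor,\qquad J=B'K .
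\]
We choose a large $B$, then a large integer $B'$, then a small $\zeta\le1$. The constants in Steps 2 and 3 do not depend on $B'$ or $\zeta$. Note that $M/K\asymp\rho_n$ and $h^dM^2=B^2\log n/n$.

\emph{Step 1: Construction.} Let $\wt\tau$ be the local polynomial estimator with bandwidth $h$ from the first third. Split the second third into $K$ groups of size at least $n/(4K)$. Let $\wh\tau_{ij}(x)$ be the estimator from group $i$ with bandwidth $2^{-j}h$, for $0\le j\le J$, and put $\wh\tau_{i,-1}=0$. With $a_k$ from Lemma~\ref{lem:poly}, define polynomials in a complex variable $z$ by
\[
G_i(z)=\frac1M\sum_{j=0}^J\{\wh\tau_{ij}(x)-\wh\tau_{i,j-1}(x)\}z^j,\qquad Q(z)=\sum_{k=0}^Ka_k\prod_{i=1}^kG_i(z).
\]
Let $R(x)$ be the sum of the coefficients of $z^0,\dots,z^J$ in $Q$. Let $\bar R(x)$ be $R(x)$ clipped to $[-n,n]$. Define
\[
\wh D(x)=\I\{\wt\tau(x)>M/2\}+\I\{|\wt\tau(x)|\le M/2\}\,\bar R(x).
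\]

Condition on the covariates $\bX$ of the first two thirds, and write $E_\bX$ for the conditional expectation. Call $x$ good if the events of Lemma~\ref{lem:lp} hold for $\wt\tau(x)$ and for all $\wh\tau_{ij}(x)$. For small $\zeta$ we have $2^{Jd}\le h^{-s}$, so $Nh^d$ in that lemma is always at least $h^{-s}/4$. Hence each $x$ in the support is good with probability at least $1-n^{-6}$, for large $n$. For $B$ large and good $x$, the lemma also gives
\begin{equation}\label{eq:screen}
P(|\wt\tau(x)-\tau(x)|>M/4\mid\bX)\le n^{-6}.
\end{equation}

In Steps 2 and 3, fix a good $x$ with $|\tau(x)|\le M$. By Lemma~\ref{lem:lp}, the coefficient of $z^j$ in $G_i$ has conditional mean at most $C2^{-js}$ in absolute value and conditional $L^2$ norm at most $C2^{jd/2}$. The polynomials $G_1,\dots,G_K$ are conditionally independent.

\emph{Step 2: The mean of $R$.} Put $g_i=E_\bX G_i$, so that $E_\bX Q=\sum_ka_k\prod_{i\le k}g_i$. On the circle $|z|=2^{s/2}$ we have $|g_i(z)|\le C$, and hence $|E_\bX Q(z)|\le C^K$. By Cauchy's estimate, the coefficient of $z^j$ in $E_\bX Q$ is at most $C^K2^{-js/2}$ in absolute value. Summing over $j>J$ gives
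\[
|E_\bX R-E_\bX Q(1)|\le C^K2^{-Js/2}.
\]
The sum defining $G_i(1)$ telescopes, so $|g_i(1)-\tau(x)/M|\le C2^{-Js}$. Replacing the factors one at a time gives $|E_\bX Q(1)-q(\tau(x)/M)|\le C^K2^{-Js}$. For $B'$ large, therefore,
\begin{equation}\label{eq:meanR}
|E_\bX R-q(\tau(x)/M)|\le e^{-K}.
\end{equation}

\emph{Step 3: The second moment of $R$.} On the circle $|z|=2^{-d}$, each $G_i(z)$ has conditional $L^2$ norm at most $C$. By independence, that of $Q(z)$ is at most $C^K$. By Cauchy's formula and Minkowski's inequality, the coefficient of $z^j$ in $Q$ has conditional $L^2$ norm at most $C^K2^{jd}$. Hence
\begin{equation}\label{eq:varR}
(E_\bX R^2)^{1/2}\le2C^K2^{Jd}\le n^{\zeta'},
\end{equation}
where $\zeta'\le1/4$ can be made arbitrarily small by the choice of $\zeta$. In particular, $|E_\bX(R-\bar R)|\le E_\bX R^2/n\le n^{-1/2}$.

\emph{Step 4: The risk.} Let $x$ be good with $0<|\tau(x)|\le M$. The variables $\wt\tau(x)$ and $\bar R(x)$ are conditionally independent. By \eqref{eq:screen}, \eqref{eq:meanR} and Lemma~\ref{lem:poly},
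\[
|E_\bX\wh D(x)-\I\{\tau(x)>0\}|\le n^{-6}+n^{-1/2}+e^{-K}+C(1+K|\tau(x)|/M)^{-p}\le C(1+K|\tau(x)|/M)^{-p}.
\]
If $x$ is good and $|\tau(x)|>M$, then $\wh D(x)=\I\{\tau(x)>0\}$ with conditional probability at least $1-n^{-6}$. We always have $|\wh D|\le n$, and ties contribute nothing to $W$. Thus \eqref{eq:peel} gives
\[
E|E_\bX W|\le C(M/K)^{1+\alpha}+Cn^{-5}.
\]
Given $\bX$, the variables $\wh D(x)$ and $\wh D(x')$ are independent when $\|x-x'\|_\infty>2h$. Since the density is bounded, \eqref{eq:varR} gives
\[
E\Var(W\mid\bX)\le Ch^d\,E\int\tau(x)^2\Var\{\wh D(x)\mid\bX\}\,dP_X(x)\le Ch^d(M^2n^{2\zeta'}+n^{-4})\le Cn^{2\zeta'-1}\log n .
\]
Similarly, $E\int\wh D^2dP_X\le Cn^{2\zeta'}$. By \eqref{eq:risk}, the risk is at most $C\rho_n^{1+\alpha}+Cn^{\zeta'-1/2}(\log n)^{1/2}$. Because $s(1+\alpha)/(2s+d)<1/2$, the first term dominates when $\zeta'$ is small. \qed

\subsection{Proof of Theorem~\ref{thm:threshold}(a)}\label{sec:proofa}
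\emph{The contrast.} We use the bandwidth selection of \citet{lms} on the training fold, of size $N$. Take $k_0$ from the upper bound on $s$. For the integers $j\ge0$ with $N2^{-jd}\ge\log^2n$, let $\wh\tau_j$ be the estimator with bandwidth $2^{-j}$, and put $t_j=(N2^{-jd})^{-1/2}\log n$. Let $\wh\jmath(x)$ be the smallest $j$ with $|\wh\tau_j(x)-\wh\tau_{j'}(x)|\le4t_{j'}$ for all $j'\ge j$. Let $\wh\tau(x)$ be $\wh\tau_{\wh\jmath(x)}(x)$ clipped to $[-2,2]$.

Let $j^*$ be the smallest $j$ for which the bias bound $C2^{-js}$ is at most $t_j$. Fix $x$ in the support. By Lemma~\ref{lem:lp}, with probability at least $1-n^{-2}$ we have $|\wh\tau_j(x)-\tau(x)|\le2t_j$ for all $j\ge j^*$. On this event $\wh\jmath(x)\le j^*$, and
\[
|\wh\tau(x)-\tau(x)|\le6t_{j^*}\le C(\log^2n/n)^{s/(2s+d)}.
\]
This is $o(b_n)$ when $2\alpha s>d$. By Fubini's theorem, the quantity in Assumption~\ref{as:tau} has expectation at most $4n^{-2}$ for large $n$.

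\emph{The other functions.} Take $\wh\pi_1=\pi_1$. Estimate $\mu_a$ and $\sigma_a^2$ by the sample mean and variance within arm $a$ on a grid of $\lceil n^{1/(2d)}\rceil^d$ equal cubes, using $0$ on empty cubes. For a bounded response, the mean squared error of such cell averages is at most a constant times the sum of two terms: the number of cells divided by $n$, and the squared $L^2$ error of the best piecewise constant approximation \citep[Chapter 4]{gyorfi}. Both tend to zero for fixed $P$, and uniformly over $\cH_0$. As $\sigma_a^2\ge1/L$, the plug-in $\wh w$ is consistent and $\sigma_*^2\ge1/L$. So Theorem~\ref{thm:valid} applies.

\emph{Efficiency within $\cH$.} Only the paths in Section~\ref{sec:prooflam} need to change. Let $P\in\cH(s,\alpha,L')$. In \eqref{eq:path} take $u=\max(\mu_0,\mu_1)-V(P)$ and $v=\gamma_A(X)\varepsilon/\sigma_A^2(X)$, where
\[
\gamma_0=(1-D^*)\sigma_0^2/\pi_0,\qquad \gamma_1=\gamma_0+\tau b,
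\]
and $b$ is a polynomial. Then $\tau_t=\tau(1+tb)$. Every bound that defines the model changes by a factor $1+O(t)$, so $P_t\in\cH(s,\alpha,L)$ for small $t$. The function $D^*\sigma_1^2/\pi_1-\gamma_0$ is bounded and vanishes on $\{\tau=0\}$. Polynomials are dense in $L^2(\tau^2dP_X)$, so $\tau b$ can approximate this function in $L^2(P_X)$. The corresponding scores converge to $\phi$. \qed

\section{Proofs of the Lower Bounds}
\subsection{Two Priors with Matching Moments}
\begin{lemma}\label{lem:prior}
For every even $K\ge2$ there are probability measures $\nu_0,\nu_1$ on $\{0\}\cup\{1/K\le|x|\le1\}$ with equal moments up to order $K$ and $\int x_+\,d(\nu_1-\nu_0)\ge1/(15K)$.
\end{lemma}
\begin{proof}
Let $N=2K$, and let $F(t)=\sum_{|l|<K}(1-|l|/K)e^{\mathrm{i}lt}\ge0$ be the Fej\'er kernel. For $i=0,1$, let $\nu_i$ put mass $F(t)/N$ at $\sin t$ for each $t=(2j+i)\pi/N$, $0\le j<N$. The nonzero atoms have modulus at least $\sin(\pi/N)\ge1/K$.

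Suppose $G(t)=F(t)g(\sin t)$ has absolutely summable Fourier coefficients $\wh G$. Then
\[
\int g\,d\nu_i=\sum_{r\in\mathbb Z}(-1)^{ri}\,\wh G(rN).
\]
If $g$ is a polynomial of degree at most $K$, then $G$ has degree less than $N$ and only $r=0$ contributes. So both measures have mass one and their moments agree.

Now take $g(x)=|x|$. The Fourier coefficient of $|\sin t|$ at $l\ne0$ is $-2/\{\pi(l^2-1)\}$ for even $l$ and $0$ for odd $l$. Hence $\wh G(rN)\le0$ for all odd $r$, and
\[
-\wh G(\pm N)\ge\frac{2}{\pi(3K)^2}\sum_{|l|<K,\ l\text{ even}}(1-|l|/K)=\frac1{9\pi K}.
\]
Therefore $\int|x|\,d(\nu_1-\nu_0)\ge4/(9\pi K)$. The claim follows from $x_+=(x+|x|)/2$.
\end{proof}

\subsection{A Family of Distributions}
Choose a probability $\Lambda$ on $[0,1]^d$ and a $C^s$ function $\omega$ with values in $[0,1]$, supported in the open cube. In general, take $\Lambda$ uniform on $[1/4,3/4]^d$ and $\omega$ smooth and equal to $1$ there. If $\alpha s\le1$, we may instead take $\Lambda$ uniform on $[0,1]^d$ and $\omega(u)=(1-16\|u-u_0\|_2^2)_+^s$, where $u_0$ is the center. In both cases
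\[
a:=\int\omega\,d\Lambda>0,\qquad \Lambda(0<\omega\le t)\le Ct^\alpha\quad(t>0).
\]

Let $h$ be a power of $1/2$, and divide $[0,1]^d$ into $m=h^{-d}$ cubes. Draw $X$ by choosing a cube uniformly and sampling from the rescaled $\Lambda$. This design satisfies condition (ii) with a constant depending only on $d$. Let $\omega_j$ be $\omega$ rescaled to cube $j$, and let $M=\kappa h^s$. For $\theta\in[-1,1]^m$, define $P_\theta$ by
\[
Y\in\{-1,1\},\qquad \mu_0=0,\qquad \mu_1=\tau=M\sum_j\theta_j\omega_j .
\]
For a small constant $\kappa\le1$, all conditions of $\cH_0$ hold except possibly the margin condition. Also
\[
V(P_\theta)=\frac{aM}{m}\sum_j(\theta_j)_+ .
\]
Suppose at most $2vm$ coordinates of $\theta$ are nonzero, and each of these has modulus at least $1/K$. Then $P_\theta(0<|\tau|\le t)\le2vC(tK/M)^\alpha$. Thus, for a small constant $\kappa'$,
\begin{equation}\label{eq:margin}
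v\le\kappa'(M/K)^\alpha\quad\text{implies}\quad P_\theta\in\cH_0 .
\end{equation}

Consider two priors under which the $\theta_j$ are independent and identically distributed, with moments $m_k$ and $m_k'$. Given the covariates and treatments, outcomes in different cubes are independent under each mixture. Relative to fair signs, the $N_j$ treated outcomes in cube $j$ have likelihood $\prod_i\{1+M\theta_j\omega_j(X_i)Y_i\}$.

Expand this product in the orthonormal monomials of the $Y_i$. The squared $L^2$ distance $\chi_j$ between the two mixture likelihoods is at most $\sum_k\binom{N_j}kM^{2k}(m_k-m_k')^2$. If the cube has probability $p_0$, then $E\binom{N_j}k\le(np_0)^k/k!$. Hence
\begin{equation}\label{eq:chi}
E\chi_j\le\sum_{k\ge1}\frac{\beta^k}{k!}(m_k-m_k')^2,\qquad \beta=np_0M^2 .
\end{equation}
In the present design, $p_0=h^d$.

\subsection{Proof of the Lower Bound in Theorem~\ref{thm:rate}}\label{sec:lower}
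For the term $n^{-1/2}$, take uniform $X$, $Y\in\{-1,1\}$ and $\mu_0=\mu_1\equiv t$, and compare $t=0$ with $t=n^{-1/2}/2$. The Kullback--Leibler divergence of the samples is bounded, so Le Cam's two-point method applies. It remains to treat $2\alpha s<d$.

Let $K$ be the smallest even integer that is at least $4\log n$. Let $h$ be the largest power of $1/2$ with $2^dnh^{2s+d}\le K/e^2$, so that $M/K\asymp\rho_n$. Put $v=\kappa'(M/K)^\alpha$. Under prior $i\in\{0,1\}$, let the $\theta_j$ be independent with law $(1-v)\delta_0+v\nu_i$, where $\delta_0$ is the point mass at zero.

Since $\alpha s<d$, we have $vm\ge n^c$. By \eqref{eq:margin}, $P_\theta\in\cH_0$ with prior probability $1-o(1)$. The two prior means of $V(P_\theta)$ differ by at least $4\Delta$, where
\[
\Delta=avM/(60K)\asymp\rho_n^{1+\alpha}.
\]
The prior standard deviations are at most $M\sqrt{v/m}=o(\Delta)$.

The moments agree up to order $K$, and $\beta\le K/e^2$. So \eqref{eq:chi} gives
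\[
E\chi_j\le4\sum_{k>K}\frac{\beta^k}{k!}\le4(\beta/K)^Ke^K\le4e^{-K}.
\]
The total variation distance between the two mixture laws of the sample is at most $\sum_jE\chi_j^{1/2}/2\le me^{-K/2}=o(1)$.

Given $T_n$, guess the prior whose mean of $V$ is nearer to $T_n$. The guess is correct whenever $|T_n-V(P_\theta)|<\Delta$ and $V(P_\theta)$ is within $\Delta$ of its prior mean. No test has average error below $1/2-o(1)$. Therefore
\[
\sup_{P\in\cH_0}P(|T_n-V(P)|\ge\Delta)\ge1/2-o(1),
\]
which proves the bound. \qed

\subsection{Proof of Theorem~\ref{thm:threshold}(b)}
Fix a small $\beta_0\in(0,1)$. Let $h$ be the largest power of $1/2$ with $\beta=nh^dM^2\le\beta_0$, so that $\beta\ge2^{-2s-d}\beta_0$. Put $v=\kappa''m^{-1/2}$ with $\kappa''=\kappa'\kappa^\alpha$. Since $2\alpha s\le d$, we have $v\le\kappa'M^\alpha$.

Let the $\theta_j$ be independent, equal to $\pm1$ with probability $v/2$ each and $0$ otherwise. As $vm\to\infty$, \eqref{eq:margin} with $K=1$ shows that, with prior probability $1-o(1)$,
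\[
P_\theta\in\cH_0\qquad\text{and}\qquad \sqrt n\,V(P_\theta)\ge\sqrt n\,aMv/4\ge c\sqrt{\beta_0}.
\]
Compare the mixture with $P_0$, for which $\theta=0$ and $V=0$. Here $\chi_j$ is a chi-square divergence, so it bounds the Kullback--Leibler divergence in cube $j$. By \eqref{eq:chi}, the total divergence is at most $mv^2\sum_{k\ge2}\beta^k/k!\le C\beta_0^2$. By Pinsker's inequality, the total variation distance is at most $C\beta_0$.

Suppose $T_n$ were uniformly asymptotically normal with bounded scale. The event $\{T_n\le0\}$ would have probability $1/2+o(1)$ under $P_0$, and at most $\Phi(-c\sqrt{\beta_0})+o(1)$ under the mixture. Thus $1/2-\Phi(-c\sqrt{\beta_0})\le C\beta_0$, with $c$ and $C$ independent of $\beta_0$. This fails for small $\beta_0$. \qed

\subsection{Proof of Theorem~\ref{thm:threshold}(c)}
Give the cube $S_i=[2^{-i},2^{1-i}]^d$ probability $p_i=(2^d-1)2^{-id}$, for $i\ge1$. Inside $S_i$, use the construction of Section~\ref{sec:lower} for a sample size $n_i$, keeping only the grid cubes that lie in $S_i$. Each has probability $p_0=(2^d-1)h_i^d$, so again $\beta\le K/e^2$. Condition (ii) holds for the whole design, because it holds at scales within each $S_i$ and $P_X([0,2^{-j}]^d)=2^{-jd}$.

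Condition each of the two priors on $S_i$ on the event that at most a fraction $2v_i$ of the coefficients are nonzero. The margin condition then holds given $X\in S_i$, and hence overall. The bumps have disjoint supports, so for small $\kappa$ the H\"older bounds also hold. Every distribution in this family belongs to $\cH_0$.

Independently for each $i$, choose one of the two priors by a fair coin. Since $2\alpha s<d$, we can choose $n_i$ increasing so fast that $p_i\Delta_i\ge i/\sqrt{n_i}$ and all the $o(1)$ terms for $S_i$ are at most $1/i$. Condition on the coefficients outside $S_i$ and repeat the testing argument of Section~\ref{sec:lower}. It shows that the prior average of
\[
P_\theta\bigl(\sqrt{n_i}\,|T_{n_i}-V(P_\theta)|\ge i\bigr)
\]
is at least $1/2-C/i$. By the reverse Fatou lemma, for some $\theta$ the upper limit of this probability is at least $1/2$. \qed

\subsection{Proof of Corollary~\ref{cor:l1}}
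Take $d=1$ and $\alpha=0$. For the upper bound, split the observation into independent white noise observations of $f$, two with precision $n/3$ and $K$ with precision $n/(3K)$ \citep{nemirovski}. Replace $\wh\tau_h(x)$ by the value at $x$ of the projection of $dY$ onto polynomials of degree $k_0$ on $[x-h,x+h]\cap[0,1]$. This estimator is Gaussian with bias at most $Ch^s$ and variance at most $C/(Nh)$, where $N$ is the precision. So it satisfies Lemma~\ref{lem:lp} with no exceptional event, and estimators on disjoint windows are independent.

Construct $\wh D$ as in Section~\ref{sec:upper}, and report $\int(2\wh D-1)\,dY'$, where $Y'$ is the unused copy. Given $\wh D$, its mean is $\int|f|+2W$ and its variance is $3n^{-1}\int(2\wh D-1)^2$. Steps 2 to 4 therefore give risk at most $C\rho_n$.

For the lower bound, take $f=M\sum_j\theta_j\omega_j$ with uniform $\Lambda$ and the priors of Section~\ref{sec:lower}. The sufficient statistics are independent $N(\theta_j\sqrt{\beta'},1)$ variables, with $\beta'=nM^2\int\omega_j^2\le\beta$. Expanding their likelihoods in Hermite polynomials gives \eqref{eq:chi} again. Finally, $\int|f|=aMm^{-1}\sum_j|\theta_j|$, and its prior means differ by at least $8\Delta$. The same testing argument gives the lower bound $c\rho_n$. \qed

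\end{document}
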